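\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Qbar{\overline{\Q}}
\newcommand\hhat{\hat h}
\newcommand\St{\widetilde S}
\newcommand\cZ{\mathcal Z}
\newcommand\cG{\mathcal G}
\newcommand\cP{\mathcal P}
\newcommand\cC{\mathcal C}
\newcommand\cL{\mathcal L}
\newcommand\End{\operatorname{End}}
\newcommand\var{\operatorname{var}}
\newcommand\ov{\overline}

\begin{document}

\title{Small points and families of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

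\begin{abstract}
We reduce the relative Bogomolov conjecture to abelian schemes of Picard number one. In particular, we prove it, over a base of any dimension, when each simple factor is isotrivial, elliptic, or of Picard number at least two. This extends theorems of DeMarco--Wang--Ye, DeMarco--Mavraki and K\"uhne on products of elliptic curves. Over a curve, we prove the conjecture whenever the Picard number is at least two. We also prove it over a curve, for any Picard number, if one specialization of the section has infinite order and lies in a proper algebraic subgroup. Finally, we show that the form of Zhang's conjecture concerning regulators of several sections is false.
\end{abstract}

\maketitle

\section{Introduction}

DeMarco, Wang and Ye \cite{DWY} extended a theorem of Masser and Zannier \cite{MZ1} on the Legendre curves $E_t=\{y^2=x(x-1)(x-t)\}$ from torsion points to points of small N\'eron--Tate height.

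\begin{theorem}[DeMarco--Wang--Ye]\label{DWY}
Let $P,Q$ be linearly independent points of the Legendre curve with $x$-coordinates in $\Qbar(t)$. For some $\epsilon>0$, the inequality $\hhat(P_t)+\hhat(Q_t)<\epsilon$ has finitely many solutions $t\in\Qbar\setminus\{0,1\}$.
\end{theorem}

This is a case of a general conjecture. Let $S$ be an irreducible quasiprojective variety over $\Qbar$, let $A\to S$ be an abelian scheme of relative dimension $g$, and let $\hhat$ be the fiberwise N\'eron--Tate height of a symmetric, relatively ample line bundle. A section $P$ {\em generates} $A$ if its multiples are Zariski dense in $A$. It is {\em small} if
$$\{t\in S(\Qbar):\hhat(P_t)<\epsilon\}$$
is Zariski dense in $S$ for every $\epsilon>0$.

\begin{conjecture}[Relative Bogomolov conjecture]\label{RBC}
If a small section generates $A$, then $\dim S\geq g$.
\end{conjecture}

\begin{remark}
For simple families over a curve the conjecture is due to Zhang \cite[\S4]{ZhICM}, and in general to Dimitrov, Gao and Habegger \cite{DGH}. It is usually stated for subvarieties $X\subset A$; these become sections after base change to $X$. The isotrivial case is the theorem of Ullmo and Zhang \cite{Ul,Zh}. For fibered products of elliptic curves it was proved by DeMarco and Mavraki \cite{DM1} when $\dim S=1$, and by K\"uhne \cite{K2} in general. The version for torsion points is a theorem of Gao and Habegger \cite{GH}. See \cite{Xue} for recent work motivated by the conjecture.
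\end{remark}

In this article we go beyond products of elliptic curves. Endomorphisms, factors, quotients and the Picard number of $A$ always refer to its geometric generic fiber. Theorem \ref{DWY} is the case $A=E\times E$ of our first result.

\begin{theorem}\label{curves}
Let $S$ be a curve, and suppose that $A$ has Picard number at least two. If $P$ generates $A$, then for some $\epsilon>0$ the set $\{t\in S(\Qbar):\hhat(P_t)<\epsilon\}$ is finite.
\end{theorem}

By Albert's classification, the Picard number is one only when $A$ is simple and $\End(A)\otimes\Q$ is $\Q$, an imaginary quadratic field, or a definite quaternion algebra over $\Q$.

For bases of higher dimension, let $\var(A,P)$ be the least transcendence degree over $\Qbar$ of a field of definition for the geometric generic fiber of $(A,P)$. Equivalently, after an isogeny and a choice of level structure, it is the dimension of the image of $t\mapsto(A_t,P_t)$ in the universal abelian variety $\mathfrak A_g$.

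\begin{theorem}\label{main}
Conjecture \ref{RBC} holds if every simple factor of $A$ is isotrivial, or has dimension one, or has Picard number at least two.

More precisely, suppose that a small section $P$ generates $A$ and that $\dim S<g$. Then $A$ has a non-isotrivial simple quotient $B$ of Picard number one in which the image $Q$ of $P$ satisfies $1\leq\var(B,Q)<\dim B$. Thus Conjecture \ref{RBC} is equivalent to its special case of Picard number one.
\end{theorem}

We do not settle that last case. A different argument covers it over a curve when one fiber is special.

\begin{theorem}\label{fiber}
Let $S$ be a smooth curve and let $P$ generate $A$. Suppose that, for some $t_0\in S(\Qbar)$, the point $P_{t_0}$ has infinite order and lies in a proper algebraic subgroup of $A_{t_0}$. Then $P$ is not small.
\end{theorem}

Example \ref{pell} applies this to a family with $\End(A)=\Z$. We know of no earlier case of Conjecture \ref{RBC} for a non-isotrivial simple family of dimension $g\geq2$ over a curve.

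In \cite[\S4]{ZhICM}, the conjecture for simple families is phrased for a finitely generated group of sections, with $\hhat(P_t)$ replaced by the regulator, that is, the determinant of the height pairing on the specializations of a basis. For families with real multiplication, Theorem \ref{curves} proves this in rank one. It fails in rank $g$.

\begin{prop}\label{regulator}
Let $A$ be non-isotrivial over a curve, with $\End(A)\otimes\Q$ a totally real field of degree $g\geq2$, and let $P$ be a section of infinite order. Then the regulator of $\End(A)\cdot P$ tends to $0$ along a sequence of distinct parameters.
\end{prop}

As in \cite{DWY,DM1,K2}, the proofs of Theorems \ref{curves} and \ref{main} begin by comparing the limit measures given by equidistribution for different heights. We then let monodromy act on the holomorphic variables alone, an idea of Andr\'e, Corvaja and Zannier \cite{ACZ} that is also used in \cite{DM2,K2}. The computations in \cite{K2} depend on having one-dimensional factors. Here the comparison is expressed instead as a rank condition on a projective variety of conormal spaces. The condition fails at suitable limit points of that variety.

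\subsection{Analytic statements}\label{analytic}
Smallness and generation do not depend on the line bundle. They are unchanged by isogenies and by dominant, generically finite base changes, and they pass to quotients. So we assume that $S$ is smooth, that all endomorphisms are defined over $S$, and that the algebraic monodromy group is connected. Put $d=\dim S$.

Over the universal cover $\St$ of $S(\C)$, the space $V=H_1(A_t,\R)$ is constant. It carries a Riemann form $\psi$ and complex structures $J_t$, with $\psi(v,J_tv)>0$ for $v\neq0$. The Lagrangian subspace $F_t=\ker(J_t+i)\subset V_\C$ varies holomorphically, and $\operatorname{Lie}A_t=V_\C/F_t$.

A {\em projector} is an idempotent of $\End(A)\otimes\R$ that is self-adjoint for $\psi$. The self-adjoint elements form the real N\'eron--Severi space of $A$. By the spectral theorem, the Picard number is one if and only if $0$ and $1$ are the only projectors. We write $g_e=\dim eF_t$.

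Choose a holomorphic logarithm of $P$ on $\St$, and regard its value at $t$ as an affine subspace $\Lambda_t\subset V_\C$ with direction $F_t$. The unique real point $\beta(t)$ of $\Lambda_t$ defines the {\em Betti map} $\beta:\St\to V$. The section is {\em non-degenerate} if $d\beta$ is injective somewhere. For $x\in\Lambda_t$, let
$$\nu_{t,x}:T_t\St\longrightarrow V_\C/F_t$$
be the derivative, modulo $F_t$, of any local section of $\Lambda$ through $x$. This map is complex linear and does not depend on the section. In particular, $\nu_{t,\beta(t)}=d\beta$ under the identification $V=V_\C/F_t$. When $\nu_{t,x}$ is injective, the {\em conormal space}
$$N_{t,x}=\{n\in F_t:\psi(n,\nu_{t,x}\xi)=0\mbox{ for all }\xi\in T_t\St\}$$
has dimension $k=g-d$. For non-degenerate $P$, let $\cZ$ be the Zariski closure of the set of conormal spaces in the Grassmannian of $V_\C$. It is irreducible, since the pairs $(t,x)$ with $\nu_{t,x}$ injective form a connected complex manifold.

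\begin{theorem}\label{rank}
Suppose that $P$ is small, non-degenerate and generates $A$, and that $d<g$. Let $e$ be a projector.
\begin{enumerate}
\item The dimension of $eN$ is the same for all $N\in\cZ$.
\item If $eF_t$ is not constant in $t$, this dimension is less than $g_e$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{curves}}
Suppose that $P$ is small. We have $d=1<g$, so by Lemma \ref{nonconstant} below, $A$ is not isotrivial and $P$ is non-degenerate. Choose a projector $e\neq0,1$. After exchanging $e$ and $1-e$ if necessary, $eF_t$ is not constant. Where $d\beta\neq0$, the space $N=N_{t,\beta(t)}$ has dimension $g-1$, and $\dim eN<g_e$ by Theorem \ref{rank}. Hence $N$ contains $(1-e)F_t$, which means that $(1-e)\,d\beta=0$. This contradicts Lemma \ref{nonconstant}. \qed

\bigskip
\section{Monodromy}

This section collects what we need from Hodge theory. The fundamental group of $S(\C)$ acts on $V$ by affine maps, with $\Lambda_{\gamma t}=\gamma\Lambda_t$. Let $\cG$ be the Zariski closure of its image, and let $G$ be the group of linear parts of $\cG$. Let $\mathfrak g$ and $\mathfrak m$ be the real Lie algebras of $G$ and of the Hodge group of a very general fiber. Then $\mathfrak m$ contains every $J_t$, and its commutant is $\End(A)\otimes\R$.

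\begin{theorem}[Deligne, Andr\'e]\label{monodromy}
\ \begin{enumerate}
\item The algebra $\mathfrak g$ is a semisimple ideal of $\mathfrak m$, and the $J_t$ are all conjugate under $G(\R)$.
\item Write $V=V_0\oplus V'$, where $V_0$ is the space of $G$-invariants and $V'$ is its $G$-stable complement. Then $V_0$ is the homology of the largest constant factor $A_0$ of $A$. If $P$ generates $A$, then $\cG(\C)$ contains all translations by $V'_\C$.
\end{enumerate}
\end{theorem}

See \cite[\S4]{De}, \cite[Theorem 1]{An} and \cite[\S3]{Mo}. The last assertion is obtained as follows. By \cite[Theorem 1 and Proposition 1]{An}, $\cG$ is normal in the generic Mumford--Tate group of the $1$-motive $[\Z\to A]$, and that group contains all translations when $P$ generates $A$. Taking commutators, $\cG$ contains the translations by $\gamma v-v$ for $\gamma\in G$, and these span $V'$.

By (1), $\mathfrak m$ is the direct sum of $\mathfrak g$ and its centralizer $\mathfrak z$, and
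\begin{equation}\label{split}
J_t=H_t+C,\qquad H_t\in\mathfrak g,\quad C\in\mathfrak z,
\end{equation}
where $H_t$ is semisimple and $C$ does not depend on $t$.

\begin{lemma}\label{nonconstant}
Suppose that $P$ generates $A$, and that $P$ is small or $A_0=0$. Then $d\geq\dim A_0$, and $e\beta$ is nonconstant for every projector $e\neq0$.
\end{lemma}

\proof
The section defines a morphism $S\to A_0$. If $P$ is small, the closure of its image is a torsion coset by Zhang's theorem \cite{Zh}. As $P$ generates, the morphism is dominant. So in both cases $d\geq\dim A_0$, and the image of the $V_0$-component of $\beta$ contains an open set.

Suppose that $e\beta$ is a constant $c$. The monodromy, and therefore $\cG$, preserves the affine subspace $\{x:ex=c\}$. Theorem \ref{monodromy} gives $eV'=0$. Then $e$ is constant on an open subset of $V_0$, so $e=0$.
\qed

\bigskip
\section{Equidistribution}

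Here we prove Theorem \ref{rank}, keeping its hypotheses throughout.

\subsection{Comparing measures}
For a self-adjoint $\alpha\in\End(A)\otimes\R$, put
$$\omega_\alpha(\xi,\eta)=\psi(\alpha\,d\beta(\xi),d\beta(\eta)).$$
This is a $(1,1)$-form on $S(\C)$. If $\alpha$ is rational and positive definite, it corresponds to a symmetric, relatively ample $\Q$-line bundle $L_\alpha$. Up to a constant, $\omega_\alpha$ is the pullback by $P$ of the Betti form of $L_\alpha$. The height $\hhat_\alpha$ of $L_\alpha$ is at most a constant times $\hhat$.

Fix a number field of definition for $S$, $A$, $P$, the polarization and the endomorphisms. A sequence of points is {\em generic} if each proper subvariety contains only finitely many of its terms.

\begin{theorem}[{\cite[Theorem 1]{K1}, \cite[Theorem 6.2.3]{YZ}}]\label{equi}
Let $\alpha$ be rational and positive definite, and let $P$ be non-degenerate. If $t_m\in S(\Qbar)$ is generic and $\hhat_\alpha(P_{t_m})\to0$, then the Galois orbits of the $t_m$ equidistribute to a positive multiple of $\omega_\alpha^d$.
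\end{theorem}

Since $P$ is small, one sequence satisfies the hypothesis for all $\alpha$. Hence
\begin{equation}\label{proportional}
\omega_\alpha^d=c(\alpha)\,\omega_1^d
\end{equation}
with $c(\alpha)$ constant on $S(\C)$. By continuity, this holds for every real positive definite $\alpha$.

We rewrite (\ref{proportional}) in terms of conormal spaces. The Hermitian form $\langle x,y\rangle=i\psi(x,\bar y)$ on $V_\C$ is positive on $F_t$ and negative on $\ov{F_t}$, so $\langle iJ_t\,\cdot\,,\cdot\,\rangle$ is positive definite. Extend the form, and the action of linear maps, to $\bigwedge^kV_\C$. Given local holomorphic frames $f_1,\dots,f_g$ of $F$ and $\xi_1,\dots,\xi_d$ of $T\St$, let $\Pi(t,x)$ be the image of
$$f_1\wedge\dots\wedge f_g\wedge\nu_{t,x}\xi_1\wedge\dots\wedge\nu_{t,x}\xi_d$$
under the isomorphism $\bigwedge^{g+d}V_\C\simeq\bigwedge^kV_\C$ defined by $\psi$. It is a Pl\"ucker vector of $N_{t,x}$ when $\nu_{t,x}$ is injective, and it is zero otherwise. The identities below do not depend on the frames. For $f\in F_t$ we have
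\begin{equation}\label{theta}
\nu_{t,x+f}=\nu_{t,x}+\theta_t(f),
\end{equation}
where $\theta_t(f)$ is the derivative, modulo $F_t$, of a section of $F$ through $f$. So $\Pi$ is holomorphic, and it is polynomial in $x$ for fixed $t$.

Suppose that $d\beta$ is injective at $t$, with image $T$ in the Hermitian space $(V,J_t)$. Equation (\ref{proportional}) says that the compression of $\alpha$ to $T$ has determinant $c(\alpha)$. By Jacobi's identity for complementary minors, the compression of $\alpha$ to $T^\perp$ has determinant $q(\alpha)=c(\alpha^{-1})\det_\C\alpha$, which does not depend on $t$. Since $N_{t,\beta(t)}=\{v+iJ_tv:v\in T^\perp\}$, the identity
\begin{equation}\label{identity}
\langle\alpha\,\Pi(t,x),\Pi(s,y)\rangle=q(\alpha)\,\langle\Pi(t,x),\Pi(s,y)\rangle
\end{equation}
holds when $s=t$ and $x=y=\beta(t)$.

\subsection{Separating the variables}

\begin{lemma}\label{separate}
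Identity (\ref{identity}) holds for all $t,s\in\St$, $x\in\Lambda_t$ and $y\in\Lambda_s$.
\end{lemma}

\proof
By the signs of the Hermitian form, $F_t\cap\ov{F_s}=0$. So $\Lambda_t$ and $\ov{\Lambda_s}$ meet in a single point $x(t,s)$, which is holomorphic in $t$ and antiholomorphic in $s$. With $x=x(t,s)$ and $y=\bar x$, both sides of (\ref{identity}) are holomorphic in $t$ and antiholomorphic in $s$. They agree on the diagonal, and hence on all of $\St\times\St$.

Now fix $t$ and $s$. Let $\gamma\in\cG(\C)$ have linear part $\gamma_0$ with $\gamma_0F_t\cap\ov{F_s}=0$, and let $x_\gamma$ be the point of $\Lambda_t$ with $\gamma x_\gamma\in\ov{\Lambda_s}$. On this Zariski open subset of $\cG(\C)$, the function
$$\langle\alpha\gamma_0\Pi(t,x_\gamma),\Pi(s,\ov{\gamma x_\gamma})\rangle
-q(\alpha)\langle\gamma_0\Pi(t,x_\gamma),\Pi(s,\ov{\gamma x_\gamma})\rangle$$
is regular. It vanishes on the monodromy group, by the first paragraph applied to $(\gamma t,s)$. So it vanishes identically. Taking $\gamma$ to be a translation, Theorem \ref{monodromy} gives (\ref{identity}) whenever $\bar y-x\in V'_\C$.

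For arbitrary $x$ and $y$, write $\bar y-x=v+f+\ov{f'}$, with $v\in V'_\C$ and with $f,f'$ in the constant subspace $F_t\cap V_{0,\C}$. By (\ref{theta}), we may replace $x$ by $x+f$ and $y$ by $y-f'$ without changing the Pl\"ucker vectors. This reduces us to the case just treated.
\qed

\medskip
Let $\cP\subset\bigwedge^kV_\C$ be the span of all the $\Pi(t,x)$. It contains the Pl\"ucker vectors of all $N\in\cZ$.

\begin{lemma}\label{nondeg}
The variety $\cZ$ is stable under $G(\C)$, and the Hermitian form is non-degenerate on $\cP$.
\end{lemma}

\proof
The monodromy permutes the conormal spaces, which proves the first assertion. Since $J_t$ is a scalar on $N_{t,x}\subset F_t$, equation (\ref{split}) gives
$$\exp(zC)N_{t,x}=\exp(-zH_t)N_{t,x}\in\cZ\qquad(z\in\C).$$
So $\cZ$ is stable under $\exp(zC)$. For any fixed $s$, it is then stable under $J_s=\exp(\frac\pi2H_s)\exp(\frac\pi2C)$. Thus $\cP$ is stable under $\bigwedge^k(iJ_s)$. A nonzero $\pi\in\cP$ pairs positively with its image under this map.
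\qed

\subsection{Proof of Theorem \ref{rank}}
Let $p_a$ be the projection of $\bigwedge^kV_\C$ onto the summand $\bigwedge^aeV_\C\otimes\bigwedge^{k-a}(1-e)V_\C$. For $z>0$, the element $\alpha=ze+(1-e)$ acts as $\sum_az^ap_a$. Comparing coefficients of $z$ in Lemma \ref{separate}, we find constants $q_a$ with
$$\langle p_a\pi,\pi'\rangle=q_a\langle\pi,\pi'\rangle\qquad(\pi,\pi'\in\cP).$$
Let $a$ be the largest value of $\dim eN$ on $\cZ$. It is attained on a Zariski open set, hence at some $N_{t,x}$, and then $p_a\Pi(t,x)\neq0$. The form is positive definite on $\bigwedge^kF_t$, where $p_a$ is an orthogonal projection, so $q_a>0$. By Lemma \ref{nondeg}, $p_a$ is injective on $\cP$. Therefore $\dim eN\geq a$ for every $N\in\cZ$, which proves (1).

If $eF_t$ is not constant, we can find $t$ with $d\beta$ injective, together with $f\in eF_t$ and $\xi\in T_t\St$ such that $w=\theta_t(f)\xi\neq0$. Note that $ew=w$. The space $N_{t,\beta(t)+zf}$ is defined for all but finitely many $z\in\C$, and by (\ref{theta}) it annihilates $d\beta(\xi)+zw$. Its limit as $z\to\infty$ is a subspace $N\subset F_t$ that belongs to $\cZ$ and annihilates $w$. Then $eN$ annihilates $w$, whereas $eF_t$ does not. So $\dim eN<g_e$, and (2) follows from (1). \qed

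\bigskip
\section{General position}

We next compute the ranks in Theorem \ref{rank} at a general conormal space. No smallness is needed in this section.

\subsection{Two theorems of Gao}

\begin{theorem}[{\cite[Theorem 1.1]{G2}}]\label{betti}
If $P$ generates $A$, the generic real rank of $d\beta$ is
$$2\min_B\big(\dim B+\var(A/B,P\bmod B)\big),$$
where $B$ runs over the abelian subvarieties of the geometric generic fiber.
\end{theorem}

Call $(A,P)$ {\em minimal} if $P$ generates $A$, the map $S\to\mathfrak A_g$ is unramified, $d<g$, and $\var(A/B,P\bmod B)\geq\dim A/B$ for every $B\neq0$. For a minimal pair, Theorem \ref{betti} shows that $P$ is non-degenerate, and that the Betti map of $A/B$ is generically a submersion for every $B\neq0$.

The variety $\mathfrak A_g$ is uniformized by the space of affine subspaces $x+F\subset V_\C$, with $F$ in the Siegel space of positive Lagrangians. The map $t\mapsto\Lambda_t$ lifts $S\to\mathfrak A_g$. The next statement is the weak Ax--Schanuel theorem \cite[Theorem 3.5]{G1}, combined with the description of bi-algebraic sets in \cite[\S5]{G2}.

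\begin{theorem}\label{AS}
Assume that $S\to\mathfrak A_g$ is unramified. Let $\cL$ be an irreducible analytic germ in $\St$, let $Y$ be the Zariski closure of its image in $S$, and let $\widetilde Y\supset\cL$ be a branch of the preimage of $Y$. Then $\Lambda(\widetilde Y)$ is contained in a set
$$D=\{x_0+v+F:\ v\in V'',\ F\in D'\}$$
satisfying
$$\dim Y-\dim\cL\ \geq\ \dim D-\dim\Lambda(\cL)^{\rm Zar}.$$
Here $x_0\in V$, the set $D'$ is an irreducible algebraic subset of the Siegel space, and $V''\subset V$ is a rational subspace that is a Hodge substructure at every point of $D'$.
\end{theorem}

\subsection{The general conormal space}
The argument below adapts the method of \cite{G2} to arbitrary complex subspaces of $V_\C$.

\begin{prop}\label{general}
Let $(A,P)$ be minimal, and let $U\subset V_\C$ be any subspace. For $(t,x)$ outside a proper analytic subset,
$$\dim(N_{t,x}\cap U)=\max\{0,\ \dim(F_t\cap U)-d\}.$$
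\end{prop}

\proof
Let $W$ be the $\psi$-orthogonal of $U$. We work on the open set of $t$ where $a=\dim(F_t+W)/F_t$ is maximal. There $\dim(F_t\cap U)=g-a$. Let $\rho$ be the maximal rank of $\nu_{t,x}$ as a map to $V_\C/(F_t+W)$. The general value of $\dim(N_{t,x}\cap U)$ is $g-a-\rho$, so we must show that $\rho=\min\{d,g-a\}$. Suppose instead that $\rho<d$ and $\rho<g-a$.

The pairs $(t,x)$ form a manifold of dimension $d+g$. Its map to $V_\C/W$ has rank at most $g-\dim(F_t\cap W)+\rho$. So all fibers of this map have dimension at least $d-\rho+\dim(F_t\cap W)$ at every point. Projecting a fiber to $\St$, we obtain through each $t$ an irreducible germ $\cL$ with
$$\dim\cL\geq d-\rho>0,$$
such that $\Lambda_s$ meets a fixed coset $x+W$ for all $s\in\cL$.

Apply Theorem \ref{AS} to $\cL$, and write $\dim V''=2g''$. Then $\dim D=\dim D'+g''$. For a given $F$ with $\dim(F+W)/F=a$, the cosets of $F$ that meet $x+W$ form a space of dimension $a$. These conditions are constructible, so $\dim\Lambda(\cL)^{\rm Zar}\leq\dim D'+a$. Hence $\dim Y>0$ and
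\begin{equation}\label{dimY}
\dim Y\ \geq\ d-\rho+g''-a\ >\ d-(g-g'').
\end{equation}

There are countably many rational subspaces, so one $V''$ occurs for a set of parameters $t$ that is not of measure zero. By real analyticity, it is stable under every $J_t$. It is therefore the homology of an abelian subscheme $B$ of relative dimension $g''$. Choose one of these parameters at which the Betti map $\beta\bmod V''$ of $A/B$ has its generic rank. That map is constant on $\widetilde Y$, so the generic rank is at most $2(d-\dim Y)$. If $B=0$, this contradicts non-degeneracy. If $B\neq0$, the generic rank is $2(g-g'')$, which contradicts (\ref{dimY}).
\qed

\bigskip
\section{The proof of Theorem \ref{main}}

Among the quotients $B$ of $A$ with $\var(B,Q)<\dim B$, choose one of least dimension. There is one, because $A$ qualifies. Replace $A$ by $B$, and replace $S$ by a suitable finite \'etale cover of a smooth open subset of its image in the universal abelian variety. The new pair, which we again call $(A,P)$, is minimal and small. By Lemma \ref{nonconstant}, $A$ is not isotrivial, so $0<d<g$ and $0<k<g$. We must show that $0$ and $1$ are the only projectors. This also implies that $A$ is simple.

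Proposition \ref{general} for $U=(1-e)V_\C$, together with Theorem \ref{rank}(1), gives
\begin{equation}\label{maxrank}
\dim eN=\min\{k,g_e\}\qquad\mbox{for all projectors $e$ and all }N\in\cZ.
\end{equation}

\subsection{Constant Hodge subspaces}

\begin{lemma}\label{unitary}
No nonzero $G$-stable subspace of $V_\C$ is contained in $F_t$ or in $\ov{F_t}$, for any $t$.
\end{lemma}

\proof
Fix $t$, and write (\ref{split}) as $J=H+C$. The spaces $U_\pm=\ker(C\mp i)$ are stable under $\mathfrak g$ and $J$. Since $\mathfrak g$ is semisimple, $H$ has trace zero on $U_\pm$. So $J$ has trace $\pm i\dim U_\pm$ there, which forces $J=\pm i$ and $H=0$ on $U_\pm$. Conversely, $C=J$ on $\ker H$. Thus $(\ker H)_\C=U_+\oplus U_-$ is stable under $\mathfrak g$. It is also stable under $\mathfrak z$, and so under $\mathfrak m$. Its $\psi$-orthogonal is the complementary subspace $\operatorname{im}H$. The projection $e$ onto $\ker H$ along $\operatorname{im}H$ is therefore a projector. Moreover $e\neq1$, for otherwise $J$ would commute with $G$ and $A$ would be isotrivial.

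By the Borel fixed point theorem, some $N\in\cZ$ is stable under $H$. As $H$ is semisimple, $N=eN\oplus(1-e)N$. Then (\ref{maxrank}) gives
$$k=\min\{k,g_e\}+\min\{k,g-g_e\}.$$
This is impossible when $0<k<g$ and $0<g_e<g$. Hence $\ker H=0$.

Now let $U$ be a $G$-stable subspace of $F_t$ or $\ov{F_t}$. On $U$, the map $J$ is a scalar, so $H=J-C$ commutes with $\mathfrak g$. The image of $\mathfrak g$ in $\End(U)$ has trivial center, so $U\subset\ker H=0$.
\qed

\begin{lemma}\label{flat}
Every $G$-stable subspace of $V$ is the kernel of a projector.
\end{lemma}

\proof
The algebra $\End_G(V_\C)$ is stable under $\operatorname{ad}J_t$, whose eigenvalues are among $0$ and $\pm2i$. An eigenvector for $\pm2i$ has $G$-stable image contained in $F_t$ or $\ov{F_t}$, so there is none. Thus $\End_G(V)$ commutes with every $J_t$. Being defined over $\Q$, it equals $\End(A)\otimes\R$. As $G$ is semisimple, a $G$-stable subspace is the image of an element of this algebra, and so is stable under $J_t$. Hence $\psi$ is non-degenerate on it, and the projection onto its $\psi$-orthogonal is the required projector.
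\qed

\subsection{Highest weight vectors}
Let $\cC\subset V_\C$ be the union of all $N\in\cZ$. It is a closed, irreducible cone, stable under $G(\C)$. It has two further properties.

First, $\cC$ spans $V_\C$. Indeed, Proposition \ref{general}, applied to the span $U$ of $\cC$, gives $\dim(F_t\cap U)=g$ for general $t$. So the $\psi$-orthogonal of $U$ is a $G$-stable subspace of $F_t$, and it vanishes by Lemma \ref{unitary}.

Second,
\begin{equation}\label{avoid}
\cC\cap U_\C=0\qquad\mbox{for every proper $G$-stable subspace }U\subset V.
\end{equation}
To see this, write $U=\ker e$ by Lemma \ref{flat}, with $e\neq0$. If $eF_t$ were constant, it would be $G$-stable, contrary to Lemma \ref{unitary}. So Theorem \ref{rank}(2) and (\ref{maxrank}) give $\dim eN=k$ for all $N\in\cZ$, and this is (\ref{avoid}).

Choose a maximal torus of $G_\C$ and a regular cocharacter of it that separates the weights of $V_\C$. Let $V_\lambda$ be the top weight space. The component in $V_\lambda$ of any vector is a limit of rescaled translates of that vector by the cocharacter. Hence $\cC\cap V_\lambda$ is the projection of $\cC$ to $V_\lambda$. In particular, it is a closed, irreducible cone spanning $V_\lambda$.

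A nonzero vector of $\cC\cap V_\lambda$ is a highest weight vector, so it generates an irreducible representation $W$. The space $W+\ov W$ is defined over $\R$, so it equals $V_\C$ by (\ref{avoid}). Thus $V_\C$ has length at most two.

Suppose that there is a projector $e\neq0,1$. Then $eV_\C$ and $(1-e)V_\C$ are both irreducible, and $V_\lambda$ is the sum of its intersections with them, each of dimension at most one. A closed, irreducible cone spanning a space of dimension at most two is the whole space. So $V_\lambda\subset\cC$, and $\cC$ contains a nonzero vector of $eV_\C$ or of $(1-e)V_\C$. This contradicts (\ref{avoid}), and Theorem \ref{main} is proved. \qed

\bigskip
\section{Picard number one}

With only one polarization, there is no second measure to compare. To prove Theorem \ref{fiber}, we compare two sequences of small points in the total space of $\pi:A\to S$ instead.

\subsection{Adelic line bundles}\label{adelic}
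We use the theory of Yuan and Zhang \cite{YZ}, with intersection numbers divided by the degree of the number field. A symmetric, rigidified line bundle $L$ on $A$ has a canonical integrable extension $\ov L$ with $[2]^*\ov L=4\ov L$. It computes the N\'eron--Tate height, and it is nef if $L$ is relatively ample \cite[\S6.1]{YZ}. Over a curve, the degree of $P^*\ov L$ is the mass of its curvature form \cite[Lemma 5.4.4]{YZ}.

For nef adelic line bundles on a quasiprojective variety of dimension $n$, we need three facts. We write $L^n$ for the geometric degree of $\ov L$.
\begin{enumerate}
\item[(a)] If $L^n>0$, the essential minimum of $h_{\ov L}$ lies between $\ov L^{n+1}/((n+1)L^n)$ and $\ov L^{n+1}/L^n$ \cite[Theorem 5.3.3]{YZ}.
\item[(b)] If $\ov L_1^{n+1}>(n+1)\ov L_1^n\cdot\ov L_2$, a multiple of $\ov L_1-\ov L_2$ has a nonzero effective section \cite[Theorem 5.2.2]{YZ}.
\item[(c)] If $\ov D$ is effective and $Y$ is a component of its underlying divisor, then $\ov L_1\cdots\ov L_n\cdot\ov D\geq\ov L_1\cdots\ov L_n\cdot Y\geq0$. This follows from the induction formula on projective models by passing to the limit.
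\end{enumerate}
An {\em arithmetic divisor} will mean a divisor on a projective arithmetic model, with a continuous Green function. The next lemma is the usual variational principle; compare \cite{CT}.

\begin{lemma}\label{limit}
Let $\ov L$ be nef with $L^n>0$, and let $x_m$ be a generic sequence with $h_{\ov L}(x_m)\to0$. Then $h_{\ov D}(x_m)\to\ov L^n\cdot\ov D/L^n$ for every arithmetic divisor $\ov D$.
\end{lemma}

\proof
By (a), $\ov L^{n+1}=0$. By uniform approximation, we may assume that $\ov D=\ov D_1-\ov D_2$ with $\ov D_i$ nef. We can also change the sign of $\ov D$ and add constants to its Green function. So it is enough to show that $\ov L^n\cdot\ov D>0$ implies $\liminf h_{\ov D}(x_m)\geq0$. We have
$$(\ov L+\epsilon\ov D_1)^{n+1}-(n+1)\epsilon(\ov L+\epsilon\ov D_1)^n\cdot\ov D_2=(n+1)\epsilon\,\ov L^n\cdot\ov D+O(\epsilon^2),$$
which is positive for a small rational $\epsilon>0$. By (b), $h_{\ov L}+\epsilon h_{\ov D}\geq0$ outside a proper subvariety.
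\qed

\subsection{Proof of Theorem \ref{fiber}}
Suppose that $\hhat(P_{t_m})\to0$ along a sequence of distinct parameters. Put $\ov M=P^*\ov L$. Its degree $\delta$ is positive by Lemma \ref{nonconstant}. For an arithmetic divisor $\ov D$ on the completion of $S$, Lemma \ref{limit} gives
$$\ell(\ov D):=\lim_mh_{\ov D}(t_m)=\ov M\cdot\ov D/\delta.$$
Let $w$ be the infimum of $\ell$ over effective arithmetic divisors with generic fiber $[t_0]$. By (c),
$$w\geq\hhat(P_{t_0})/\delta>0.$$
Fix such a divisor $\ov D$ with $\ell(\ov D)<3w/2$.

Let $\Sigma\subset A_{t_0}$ be a proper algebraic subgroup containing $P_{t_0}$. We may assume, after a finite \'etale base change made at the outset, that there is a torsion section $T$ with $T_{t_0}\notin\Sigma$. Blow up $\Sigma$ in a projective completion of $A$ over the completion of $S$. The exceptional divisor $R$ satisfies $R\leq\pi^*[t_0]$. Extend $R$ to an effective arithmetic divisor, and replace each of its local heights by the minimum with the corresponding local height of $\pi^*\ov D$. This gives an arithmetic divisor $\ov R$ with generic fiber $R$ and
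$$0\leq\ov R\leq\pi^*\ov D.$$

For any integer $j$, the section $jP$ meets $\Sigma$, so $(jP)^*\ov R$ is effective with generic fiber $[t_0]$. The section $jP+T$ misses $\Sigma$, so $\ov D-(jP+T)^*\ov R$ is effective with generic fiber $[t_0]$. By the definition of $w$,
\begin{equation}\label{gap}
\lim_mh_{\ov R}(jP_{t_m})\geq w,\qquad\lim_mh_{\ov R}(jP_{t_m}+T_{t_m})<w/2.
\end{equation}

Enumerate the proper subvarieties $Y_1,Y_2,\dots$ of $A$ over $\Qbar$. Since $P$ generates $A$, for each $n$ there is a $j$ such that neither $jP$ nor $jP+T$ is contained in $Y_1\cup\dots\cup Y_n$. Put $x_n=jP_{t_m}$ and $y_n=jP_{t_m}+T_{t_m}$, with $m$ large in terms of $n$ and $j$. In this way we obtain two generic sequences in $A$ whose heights for $\ov L+\pi^*\ov M$ tend to $0$. By (\ref{gap}), we can also arrange that
$$\liminf h_{\ov R}(x_n)\geq w\qquad\mbox{and}\qquad\limsup h_{\ov R}(y_n)\leq w/2.$$
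But $\ov L+\pi^*\ov M$ is nef, and its geometric degree is at least $(g+1)\,\delta\,(L|_{A_{t_0}})^g>0$. By Lemma \ref{limit}, the sequences $h_{\ov R}(x_n)$ and $h_{\ov R}(y_n)$ have the same limit. This is a contradiction. \qed

\begin{example}\label{pell}
Let $A_t$ be the Jacobian of $y^2=x^6+x^2+tx+1$, and let $P_t$ be the difference of the two points at infinity. Torsion values of such sections govern the polynomial Pell equation \cite{MZ2}.

The function $t=-(x^6+x^2+1)/x$ has six finite critical points. They are given by $5u^3+u-1=0$ with $u=x^2$, and this cubic is irreducible over $\Q$. At these points $t^2=4u(3u^2+1)^2$ is irrational, so the six critical values are distinct. The Galois group of the sextic over $\Qbar(t)$ is thus transitive and generated by transpositions, so it is $S_6$. By Zarhin's theorem \cite{Za}, $\End(A)=\Z$.

At $t=0$, the map $(x,y)\mapsto(x^2,y)$ to an elliptic curve sends $P_0$ to $0$. The map $(x,y)\mapsto(x^{-2},yx^{-3})$ to the curve $Y^2=X^3+X^2+1$ sends $P_0$ to $\pm2\cdot(0,1)$. This point has infinite order by the Nagell--Lutz theorem, as $4\cdot(0,1)$ has $X=5/4$. So $P$ generates $A$, and Theorem \ref{fiber} shows that $\hhat(P_t)$ is bounded away from $0$ outside a finite set.
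\end{example}

\bigskip
\section{Regulators}

It remains to prove Proposition \ref{regulator}. The assignments $\alpha\mapsto\ov L_\alpha$ and $\alpha\mapsto\hhat_\alpha$ are linear, and we extend heights and intersection numbers to real $\alpha$ by multilinearity. Let $e=e_1,\dots,e_g$ be the minimal projectors of $\End(A)\otimes\R=\R^g$. The vectors $e_iP_t$ are orthogonal for the height pairing. So the regulator is a constant multiple of
$$\prod_i\hhat_{e_i}(P_t),\qquad\mbox{where }\ \hhat_{e_i}\geq0\ \mbox{ and }\ \sum_i\hhat_{e_i}=\hhat.$$

\begin{lemma}\label{square}
The curve $X=P(S)$ satisfies $\ov L_e^2\cdot X=0$.
\end{lemma}

\proof
We may assume that $S$ is affine. Choose irreducible subvarieties $A=Y_0\supset\dots\supset Y_g=X$, where $Y_j$ is a component of the divisor cut out on $Y_{j-1}$ by a section $s_j$ of a fixed multiple $aL$. By its construction, $\ov L$ differs from a line bundle on a projective model by a term bounded above and below by pullbacks of arithmetic divisors on the base. So there is a nef $\ov N$ on $S$ such that every $s_j$ is an effective section of $a\ov L+\pi^*\ov N$. The class $\ov L_e$ is a limit of nef classes. Applying \S\ref{adelic}(c) repeatedly, we get
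$$0\leq\ov L_e^2\cdot X\leq\ov L_e^2\cdot(a\ov L+\pi^*\ov N)^g.$$
Consider a term $I_j=\ov L_e^2\cdot\ov L^{g-j}\cdot(\pi^*\ov N)^j$. Pulling back by $[2]$ gives $4^gI_j=4^{g+2-j}I_j$, so $I_j=0$ unless $j=2$. By the projection formula, $I_2$ is $\ov N^2$ times the number $L_e^2\cdot L^{g-2}$ computed on a fiber. That number is zero, because the Hermitian form of $L_e$ has rank one.
\qed

\medskip
The section $P$ generates $A$, and $A_0=0$. By Lemma \ref{nonconstant}, $P^*\ov L_e$ has positive degree. Let $\alpha$ tend to $e$ through rational elements with $\alpha-e$ positive definite. By Lemma \ref{square} and \S\ref{adelic}(a), the essential minimum of $t\mapsto\hhat_\alpha(P_t)$ tends to $0$. As $\hhat_e\leq\hhat_\alpha$, there are distinct parameters $t_m$ with $\hhat_e(P_{t_m})\to0$.

Let $h$ be a nonnegative Weil height of degree one on $S$. By \cite[Theorem B]{Si} and linearity, $\hhat_e(P_t)/h(t)$ tends to the degree of $P^*\ov L_e$ as $h(t)\to\infty$. So $h(t_m)$ is bounded. Since $\hhat(P_t)=O(1+h(t))$ by \cite[Theorem A]{Si}, the other factors $\hhat_{e_i}(P_{t_m})$ are bounded too. Hence the regulator tends to $0$. \qed

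\bigskip
\begin{thebibliography}{DWY}

\bibitem[An]{An} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, {\em Compositio Math.} 82 (1992).

\bibitem[ACZ]{ACZ} Y. Andr\'e, P. Corvaja and U. Zannier, The Betti map associated to a section of an abelian scheme, {\em Invent. Math.} 222 (2020).

\bibitem[CT]{CT} A. Chambert-Loir and A. Thuillier, Mesures de Mahler et \'equidistribution logarithmique, {\em Ann. Inst. Fourier} 59 (2009).

\bibitem[De]{De} P. Deligne, Th\'eorie de Hodge II, {\em Publ. Math. IH\'ES} 40 (1971).

\bibitem[DM1]{DM1} L. DeMarco and N. M. Mavraki, Variation of canonical height and equidistribution, {\em Amer. J. Math.} 142 (2020).

\bibitem[DM2]{DM2} L. DeMarco and N. M. Mavraki, Elliptic surfaces and intersections of adelic $\R$-divisors, arXiv:2012.14529.

\bibitem[DWY]{DWY} L. DeMarco, X. Wang and H. Ye, Torsion points and the Latt\`es family, {\em Amer. J. Math.} 138 (2016).

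\bibitem[DGH]{DGH} V. Dimitrov, Z. Gao and P. Habegger, A consequence of the relative Bogomolov conjecture, {\em J. Number Theory} 230 (2022).

\bibitem[G1]{G1} Z. Gao, Mixed Ax--Schanuel for the universal abelian varieties and some applications, {\em Compositio Math.} 156 (2020).

\bibitem[G2]{G2} Z. Gao, Generic rank of Betti map and unlikely intersections, {\em Compositio Math.} 156 (2020).

\bibitem[GH]{GH} Z. Gao and P. Habegger, The relative Manin--Mumford conjecture, arXiv:2303.05045.

\bibitem[K1]{K1} L. K\"uhne, Equidistribution in families of abelian varieties and uniformity, arXiv:2101.10272.

\bibitem[K2]{K2} L. K\"uhne, The relative Bogomolov conjecture for fibered products of elliptic curves, arXiv:2103.06203.

\bibitem[MZ1]{MZ1} D. Masser and U. Zannier, Torsion points on families of squares of elliptic curves, {\em Math. Ann.} 352 (2012).

\bibitem[MZ2]{MZ2} D. Masser and U. Zannier, Torsion points on families of simple abelian surfaces and Pell's equation over polynomial rings, {\em J. Eur. Math. Soc.} 17 (2015).

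\bibitem[Mo]{Mo} B. Moonen, Linearity properties of Shimura varieties I, {\em J. Algebraic Geom.} 7 (1998).

\bibitem[Si]{Si} J. H. Silverman, Heights and the specialization map for families of abelian varieties, {\em J. Reine Angew. Math.} 342 (1983).

\bibitem[Ul]{Ul} E. Ullmo, Positivit\'e et discr\'etion des points alg\'ebriques des courbes, {\em Ann. of Math.} 147 (1998).

\bibitem[Xu]{Xue} W. Xue, Equidistribution for semiabelian varieties over number fields, arXiv:2608.08262.

\bibitem[YZ]{YZ} X. Yuan and S.-W. Zhang, Adelic line bundles on quasi-projective varieties, arXiv:2105.13587.

\bibitem[Za]{Za} Yu. G. Zarhin, Hyperelliptic Jacobians without complex multiplication, {\em Math. Res. Lett.} 7 (2000).

\bibitem[Zh1]{Zh} S.-W. Zhang, Equidistribution of small points on abelian varieties, {\em Ann. of Math.} 147 (1998).

\bibitem[Zh2]{ZhICM} S.-W. Zhang, Small points and Arakelov theory, {\em Proceedings of the International Congress of Mathematicians (Berlin, 1998)}, Vol. II.

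\end{thebibliography}

\end{document}
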